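\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Zh}{\mathbb{Z}[1/2]}
\newcommand{\M}{\mathcal{M}}

\title[The first homology of hyperbolic $4$-manifolds]{Finitely presented groups and the first homology of hyperbolic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely presented group is the quotient of the fundamental group of a closed orientable hyperbolic $4$-manifold by a normal subgroup $N$ with $H_1(N;\Zh)=0$. Hence every finite group acts freely on such a manifold with finite first homology, which is a four-dimensional counterpart of a theorem of Cooper and Long. Moreover, a hyperbolic structure on a closed $4$-manifold puts no restriction on its first homology away from the prime $2$, or on the Malcev and odd pro-$p$ completions of its fundamental group.

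All our examples cover a single manifold, obtained by colouring the right-angled $120$-cell.
\end{abstract}

\maketitle

\section{Introduction}

A closed orientable \emph{hyperbolic $n$-manifold} is the quotient of $\mathbb{H}^n$ by a torsion-free cocompact lattice in $\mathrm{Isom}^+(\mathbb{H}^n)$. In every dimension $n\geq 2$ some of these lattices map onto non-abelian free groups \cite{Lub}. Thus every finitely presented group $G$ has the form $\pi_1(\M)/N$ for a hyperbolic $n$-manifold $\M$. A manifold obtained in this way bears little resemblance to $G$, because $N$ maps onto the free group of all relations of $G$, and so has infinite abelianisation unless $G$ is free.

We ask whether $N$ can be made invisible to homology in degree one. Call a group $N$ \emph{almost perfect} if $H_1(N;\Zh)=0$, that is, if every element of its abelianisation has order a power of $2$. In dimension three this is too much to require. If a closed orientable $3$-manifold had a fundamental group mapping onto $\Z^4$ with almost perfect kernel, the five-term exact sequence would give $b_1=4$ and $b_2\geq 6$, against Poincar\'e duality. We show that in dimension four there is no obstruction.

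\begin{thm}\label{thm:main}
There is a closed orientable hyperbolic $4$-manifold $\M_0$, of Euler characteristic $272$, with the following property. For every finitely presented group $G$ there are a connected finite cover $\M$ of $\M_0$ and an exact sequence
\[
1\longrightarrow N\longrightarrow \pi_1(\M)\longrightarrow G\longrightarrow 1
\]
in which $N$ is almost perfect.
\end{thm}

Cooper and Long \cite{CL} proved that every finite group acts freely on a hyperbolic rational homology $3$-sphere. The Euler characteristic rules out free actions of large groups on rational homology $4$-spheres. In dimension four one can only hope to kill the odd Betti numbers, and this can always be done.

\begin{cor}\label{cor:finite}
Every finite group acts freely, by orientation-preserving isometries, on a closed orientable hyperbolic $4$-manifold whose first integral homology is a finite $2$-group.
\end{cor}

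\begin{cor}\label{cor:completions}
For every finitely presented group $G$ there are infinitely many closed orientable hyperbolic $4$-manifolds $\M$ such that $\pi_1(\M)$ and $G$ have the same Malcev completion, the same pro-$p$ completion for every odd prime $p$, and the same first homology with coefficients in $\Zh$. In particular, every finitely generated abelian group is, up to $2$-primary torsion, the first homology of such a manifold.
\end{cor}

Belolipetsky and Lubotzky \cite{BL} realised all finite groups as isometry groups of closed hyperbolic manifolds of any given dimension, and arithmetic examples are given in \cite{BCW}. These results give no vanishing of the first Betti number. Extensions of an arbitrary $G$ by a homologically small kernel are classical outside the class of lattices. The Kan--Thurston theorem \cite{KT} provides perfect kernels. Ollivier and Wise \cite{OW}, refining the construction of Rips \cite{Rips}, obtain word-hyperbolic extensions whose kernel has property (T).

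The closest result known to us is due to Panov and Petrunin \cite{PP}, who realise every $G$ as the fundamental group of the underlying space of a hyperbolic \emph{orbifold} of dimension three or four. We use their theorem. Their kernels are small because they are generated by torsion, so our task is to remove the torsion without creating homology.

The prime $2$ cannot be dropped from Theorem \ref{thm:main}, as we explain in Section \ref{sec:covers}. We do not decide whether some closed hyperbolic $4$-manifold has trivial first integral homology.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} contains background on colourings and a criterion for a kernel to be almost perfect. In Section \ref{sec:helix} we transfer the theorem of Panov and Petrunin to the Coxeter group of a graph with $30$ vertices, the helix. In Section \ref{sec:dodeca} we colour the vertices of a dodecahedron. In Section \ref{sec:120} we lift this colouring to the facets of the $120$-cell, find the helix among them, and prove the results stated above.

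\section{Preliminaries}\label{sec:prelim}

All graphs are simple. The \emph{right-angled Coxeter group} $W(K)$ of a finite graph $K$ is generated by the vertices of $K$, subject to the relations that every generator is an involution and that adjacent generators commute. We identify a set $J$ of vertices with the subgraph it induces. Killing the generators outside $J$ defines a retraction $W(K)\to W(J)$.

\subsection{Colourings}
Let $\mathcal{P}\subset\mathbb{H}^n$ be a compact right-angled polytope, and let $K$ be the adjacency graph of its facets. The reflection group of $\mathcal{P}$ is $W(K)$. A \emph{colouring} is a map $\lambda$ from the vertices of $K$ to $\F^k$ whose image spans $\F^k$. It extends to an epimorphism $\lambda\colon W(K)\to\F^k$. It is \emph{proper} if pairwise adjacent vertices always receive linearly independent colours.

For a proper colouring, $\ker\lambda$ is torsion-free, and $\mathbb{H}^n/\ker\lambda$ is a closed manifold tessellated by $2^k$ copies of $\mathcal{P}$; see \cite{DJ} and \cite[Section 2]{FKS}. If every colour has an odd number of non-zero entries, then $\ker\lambda$ consists of words of even length, so the manifold is orientable.

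\subsection{Universal groups}
A group generated by involutions is almost perfect. An extension of an almost perfect group by an almost perfect group is almost perfect, since $H_1(-;\Zh)$ is right exact.

\begin{defn}
A group $\Gamma$ is \emph{universal} if every finitely presented group is the quotient of a finite-index subgroup of $\Gamma$ by an almost perfect normal subgroup.
\end{defn}

Theorem \ref{thm:main} says that $\pi_1(\M_0)$ is universal. Taking preimages of subgroups and using the remark on extensions, we obtain the following.

\begin{lemma}\label{lem:transfer}
If a finite-index subgroup of $\Gamma$ maps onto a universal group with almost perfect kernel, then $\Gamma$ is universal. \qed
\end{lemma}

\begin{thm}[Panov--Petrunin \cite{PP}]\label{thm:PP}
Let $\Gamma_{12}$ be the reflection group of the right-angled hyperbolic dodecahedron. For every finitely presented group $G$ there is a finite-index subgroup $\Gamma'<\Gamma_{12}$ such that the topological space $\mathbb{H}^3/\Gamma'$ has fundamental group $G$.
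\end{thm}

By Armstrong's theorem \cite{Arm}, this fundamental group is the quotient of $\Gamma'$ by the subgroup generated by its elements with fixed points. The non-trivial ones are involutions. Hence $\Gamma_{12}$, which is the right-angled Coxeter group of the $1$-skeleton of the icosahedron, is universal.

\subsection{Operations on graphs}
We shall \emph{delete} vertices, \emph{contract} edges (discarding loops and repeated edges), and \emph{double} at vertices. The double of $K$ at $v$ consists of two copies of $K-v$ glued along the subgraph $L$ induced by the neighbours of $v$.

\begin{lemma}\label{lem:moves}
Let $K'$ be obtained from $K$ by a sequence of these operations. If $W(K')$ is universal, then so is $W(K)$.
\end{lemma}

\begin{proof}
Deleting $v$ amounts to dividing $W(K)$ by the normal closure of $v$. Contracting an edge $\{u,v\}$ amounts to dividing by the normal closure of $uv$. Both normal subgroups are generated by involutions. For doubling, write
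\[
W(K)=W(K-v)*_{W(L)}\bigl(W(L)\times\langle v\rangle\bigr).
\]
The retraction onto $\langle v\rangle$ has kernel $W(K-v)*_{W(L)}vW(K-v)v$, which is the Coxeter group of the double and has index two. In each case Lemma \ref{lem:transfer} applies.
\end{proof}

\subsection{Computing the first homology of a kernel}
The formula of Choi and Park \cite{CP} expresses the cohomology of a coloured manifold, with $2$ inverted, through the subcomplexes on which a linear functional of the colour is non-zero. We need a degree-one version for certain subgroups of infinite index, which we prove directly. Its hypothesis has the same form as the criterion of Meier and VanWyk \cite{MV} for right-angled Artin groups.

\begin{prop}\label{prop:kernel}
Let $\lambda\colon W(K)\to\F^k$ be a colouring and $J$ a set of vertices of $K$. Suppose that for every non-trivial character $\chi\colon\F^k\to\{\pm1\}$ the graph
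\[
X_\chi=\{u\in K\setminus J : \chi(\lambda(u))=-1\}
\]
is non-empty and connected, and contains a neighbour of each vertex of $J$. Then the retraction $r\colon W(K)\to W(J)$ maps $\ker\lambda$ onto $W(J)$ with almost perfect kernel.
\end{prop}

\begin{proof}
The group $T=\ker r$ is generated by the involutions $wuw^{-1}$ with $w\in W(J)$ and $u\in K\setminus J$. No $X_\chi$ is empty, so $\lambda(T)=\F^k$. Therefore $W(K)=T\cdot\ker\lambda$, and $r$ maps $\ker\lambda$ onto $W(J)$ with kernel $N=T\cap\ker\lambda$.

The group $T/N=\F^k$ acts on $H_1(N;\Zh)$, which is the direct sum of its eigenmodules. Fix a character $\chi$, regard it as a character of $T$, and let $V$ be its eigenmodule. We must show that $V=0$. The order of $T/N$ is invertible on $V$, so restriction is an isomorphism
\[
H^1(T;V)\cong\mathrm{Hom}(N,V)^{T/N}.
\]
Thus the natural map $N\to V$, whose image generates $V$ over $\Zh$, extends to a map $f\colon T\to V$ satisfying $f(gh)=f(g)+\chi(g)f(h)$. It suffices to show that $f$ vanishes on $N$.

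If $s\in T$ is an involution with $\chi(s)=1$, then $2f(s)=0$, so $f(s)=0$. This settles the case where $\chi$ is trivial. Suppose that $\chi$ is non-trivial. If $s,s'\in T$ commute and $\chi(s)=\chi(s')=-1$, then $f(s)-f(s')=f(s')-f(s)$, so $f(s)=f(s')$. As $X_\chi$ is connected, the element
\[
v_w=f(wuw^{-1}),\qquad u\in X_\chi,
\]
depends only on $w\in W(J)$. Every $j\in J$ commutes with some $u\in X_\chi$, whence $v_{wj}=v_w$. So $v_w=v$ does not depend on $w$ either.

We conclude that $f$ agrees on all generators of $T$ with the crossed homomorphism $g\mapsto\frac12(1-\chi(g))v$. The two are therefore equal, and the latter vanishes on $N$.
\end{proof}

\section{Doubling the helix}\label{sec:helix}

The \emph{helix} $H$ is the graph with vertex set $\Z/30$ in which two vertices are adjacent when they differ by $\pm1$, $\pm2$ or $\pm3$. It is the $1$-skeleton of the Boerdijk--Coxeter ring of $30$ tetrahedra.

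\begin{prop}\label{prop:helix}
The group $W(H)$ is universal.
\end{prop}

\begin{proof}
By Lemma \ref{lem:moves}, it is enough to transform $H$ into the $1$-skeleton of the icosahedron.

Delete the vertices $4,6,27,29$, and contract the connected subgraph $\{7,\dots,26\}$ to a vertex $m$. In the resulting graph the vertices $0,1,2,3$ are pairwise adjacent, and the remaining edges are
\[
\{28,0\},\quad\{28,1\},\quad\{5,2\},\quad\{5,3\},\quad\{m,5\},\quad\{m,28\}.
\]
Double at $0$, which duplicates $5$ and $m$. Then double at $3$, which duplicates $28$ and both copies of $m$. We obtain the edges
\[
\{1,2\},\quad\{2,5\},\quad\{2,5'\},\quad\{1,28\},\quad\{1,28'\},
\]
together with four paths of length two, joining each of $5,5'$ to each of $28,28'$. Contract the path from $5$ to $28$ to a vertex $x$, and the path from $5'$ to $28'$ to an edge. Let $y$ and $y'$ be the midpoints of the other two paths. The graph now consists of the chordless cycle $2,1,28',5'$ and the edges
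\[
\{x,2\},\quad\{x,1\},\quad\{x,y\},\quad\{x,y'\},\quad\{y,28'\},\quad\{y',5'\}.
\]

Let $2,1,28',5'$ label the left, bottom, right and top sides of the square $[0,1]^2$. Draw the rest of the graph in this square, with
\[
x=(0,0),\qquad y=(1,\tfrac12),\qquad y'=(\tfrac12,1).
\]
A drawn vertex is adjacent to the label of a side exactly when it lies on that side. Doubling at a label therefore amounts to reflecting the picture in the corresponding side. The result is a graph drawn in a rectangle, with four labels obeying the same rule, so the operation can be repeated.

After repeated doubling, delete the four labels. In this way we obtain arbitrarily large rectangular portions of the periodic graph generated from our picture by the reflections in the sides of the square. Its vertices are the points of $2\Z^2$ and the points
\[
(2i+1,\,2j\pm\tfrac12),\qquad(2i\pm\tfrac12,\,2j+1),
\]
and each of the latter is joined to the two nearest points of $2\Z^2$. Deleting the vertices with a minus sign, and those outside a suitable square, leaves an arbitrarily large square grid with every edge subdivided once.

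Every finite planar graph is obtained from a large enough square grid by deleting vertices and edges and contracting edges \cite{RS}. In the subdivided grid, an edge of the grid is removed by deleting its midpoint, and the other midpoints are removed by contractions. Hence our operations produce every finite planar graph, including the $1$-skeleton of the icosahedron.
\end{proof}

\section{Colouring the dodecahedron}\label{sec:dodeca}

Let $\Delta$ be a regular dodecahedron resting on a face. From top to bottom its vertices form four layers $t_i$, $a_i$, $b_i$, $c_i$, with $i\in\Z/5$. We number them so that the edges are
\[
t_it_{i+1},\qquad t_ia_i,\qquad a_ib_{i\pm2},\qquad b_ic_i,\qquad c_ic_{i+1}.
\]
The faces are the top face $\{t_0,\dots,t_4\}$, the bottom face $\{c_0,\dots,c_4\}$, and
\[
U_i=\{t_{i\pm2},\,a_{i\pm2},\,b_i\},\qquad L_i=\{c_{i\pm2},\,b_{i\pm2},\,a_i\}.
\]
Call two distinct vertices \emph{cofacial}, written $\sim$, if they lie in a common face. Apart from the pairs in the top and bottom faces, the cofacial pairs are
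\begin{equation}\label{eq:cofacial}
\begin{gathered}
t_i\sim a_i,\,a_{i\pm1},\,b_{i\pm2};\qquad c_i\sim b_i,\,b_{i\pm1},\,a_{i\pm2};\\
a_i\sim a_{i\pm1},\,b_{i\pm2};\qquad b_i\sim b_{i\pm1}.
\end{gathered}
\end{equation}
A vertex is cofacial with its three neighbours and with six \emph{diagonal} vertices. Its stabiliser in the full symmetry group of $\Delta$ is transitive on the latter. The \emph{star} of a vertex consists of the vertex and its three neighbours.

Let $e_i$, $i\in\Z/5$, be the standard basis of $\F^5$, and set
\begin{equation}\label{eq:mu}
\mu(t_i)=e_{i+2},\qquad \mu(a_i)=\mu(c_i)=e_i,\qquad \mu(b_i)=e_{i+1}+e_{i+2}+e_{i+4}.
\end{equation}
The rotation $i\mapsto i+1$ acts on the colours by a linear automorphism. It is thus an admissible symmetry as in \cite[Section 2]{FKS}, and each condition below needs checking only once per orbit.

\begin{lemma}\label{lem:proper}
Pairwise cofacial vertices of $\Delta$ have linearly independent colours.
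\end{lemma}

\begin{proof}
We first show that a set $X$ of pairwise cofacial vertices lies in a face or in a star. By the symmetry of $\Delta$ we may suppose that $c_0\in X$ and, unless $X$ lies in the star of $c_0$, that $c_2\in X$. The vertices cofacial with both $c_0$ and $c_2$ are $c_1,c_3,c_4,b_1$, and $b_1$ is cofacial with neither $c_3$ nor $c_4$. So $X$ lies in the bottom face or in the star of $c_1$.

The top and bottom faces carry the standard basis. Writing $e_{ijk}=e_i+e_j+e_k$, the other cases up to rotation are as follows.
\[
\begin{array}{l|l|l}
 &\text{vertices}&\text{colours}\\ \hline
U_0& t_2,t_3,a_2,a_3,b_0 & e_4,\,e_0,\,e_2,\,e_3,\,e_{124}\\
L_0& c_2,c_3,a_0,b_3,b_2 & e_2,\,e_3,\,e_0,\,e_{024},\,e_{134}\\
\text{star of }t_0& t_4,t_0,t_1,a_0 & e_1,\,e_2,\,e_3,\,e_0\\
\text{star of }a_0& a_0,t_0,b_3,b_2 & e_0,\,e_2,\,e_{024},\,e_{134}\\
\text{star of }b_0& c_0,a_2,a_3,b_0 & e_0,\,e_2,\,e_3,\,e_{124}\\
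\text{star of }c_0& c_4,c_0,c_1,b_0 & e_4,\,e_0,\,e_1,\,e_{124}
\end{array}
\]
In every row, each colour involves a basis vector absent from the preceding colours.
\end{proof}

\begin{lemma}\label{lem:chains}
Let $\chi$ be a non-trivial character of $\F^5$, and let $Y_\chi$ be the set of vertices $y$ outside the top face with $\chi(\mu(y))=-1$. Then:
\begin{enumerate}
\item[(i)] $Y_\chi$ can be listed so that its first two members span an edge of $\Delta$ and consecutive members are cofacial;
\item[(ii)] every $t_i$ is cofacial with a member of $Y_\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S=\{i:\chi(e_i)=-1\}$. The set $Y_\chi$ consists of the $a_i$ and $c_i$ with $i\in S$, and of the $b_i$ for which $S\cap\{i+1,i+2,i+4\}$ has odd cardinality. Up to rotation there are seven non-empty sets $S$, and (i) follows from \eqref{eq:cofacial} and these lists.
\[
\begin{array}{l|l}
S & Y_\chi\\ \hline
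\{0\} & a_0,b_3,b_4,c_0,b_1\\
\{0,1\} & c_0,c_1,b_0,b_1,b_2,b_3,a_0,a_1\\
\{0,2\} & a_2,b_4,b_0,c_0,c_2,a_0\\
\{0,1,2\} & c_0,c_1,c_2,b_2,a_0,a_1,a_2\\
\{0,1,3\} & c_0,c_1,c_3,a_1,a_0,b_3,b_4,b_0,a_3\\
\{0,1,2,3\} & c_0,c_1,c_2,b_1,a_3,a_2,a_1,a_0,c_3,b_4\\
\Z/5 & c_0,c_1,c_2,c_3,c_4,b_4,b_3,b_2,b_1,b_0,a_2,a_3,a_4,a_0,a_1
\end{array}
\]
For (ii), one of $a_{i-1},a_i,a_{i+1}$ lies in $Y_\chi$ except in three cases. If $S=\{0\}$ we use $t_2\sim b_4$ and $t_3\sim b_1$, and if $S=\{0,1\}$ we use $t_3\sim b_0$.
\end{proof}

\section{Constructing the 120-cell manifold}\label{sec:120}

Inscribe $\Delta$ in the unit sphere of the imaginary quaternions. The unit quaternions that preserve $\Delta$ under conjugation form the binary icosahedral group $I^*$, of order $120$. They are the vertices of the $600$-cell, and so they index the facets of the compact right-angled $120$-cell $\mathcal{P}\subset\mathbb{H}^4$. In the adjacency graph $K$ of these facets, $g$ and $g'$ are joined exactly when $\mathrm{Re}(g'g^{-1})=\cos(\pi/5)$, that is, when their spherical distance is $\pi/5$. The orbifold Euler characteristic of $\mathcal{P}$ is $17/2$. See \cite[Section 2]{LM} for these facts.

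Consider the Hopf map
\[
h\colon I^*\longrightarrow\{\text{vertices of }\Delta\},\qquad h(g)=g\,t_0\,g^{-1}.
\]
Its fibres are the cosets $g\langle z\rangle$, where $z=\cos(\pi/3)+t_0\sin(\pi/3)$ has order $6$. Lin and Martelli \cite{LM} colour $\mathcal{P}$ by means of the analogous decomposition into cosets of a cyclic group of order $10$.

\begin{lemma}\label{lem:hopf}
Let $g\in I^*$ and $y=h(g)$.
\begin{enumerate}
\item[(i)] Of the twelve neighbours of $g$ in $K$, two lie over each neighbour of $y$ in $\Delta$, and one lies over each vertex diagonal to $y$.
\item[(ii)] If $yy'$ is an edge of $\Delta$, then $h^{-1}(\{y,y'\})$ is connected.
\item[(iii)] The preimage $J$ of the top face is isomorphic to the helix.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The neighbours of $g$ are the elements $qg$, where $q\in I^*$ has real part $\cos(\pi/5)$. These twelve quaternions $q$ act on $\Delta$ as the rotations by $\pm2\pi/5$ about its six face axes.

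Three axes pass through faces containing $y$. The six rotations about them send $y$ twice to each of its neighbours. If one of the other three axes is placed vertically, then $y$ lies in one of the two middle layers, so the rotations about this axis send $y$ to diagonal vertices. The stabiliser of $y$ preserves this set of six rotations under conjugation and is transitive on the diagonal vertices. Hence each diagonal vertex occurs once.

(ii) The two neighbours of $g$ over $y'$ are at distance at most $2\pi/5$ from each other. Distances between distinct points of a fibre are $\pi/3$, $2\pi/3$ or $\pi$, so these two neighbours have the form $g'$ and $g'z$. Right multiplication by $z$ is an automorphism of $K$. Thus, for every $j$, the vertex $gz^j$ is adjacent to $g'z^j$ and $g'z^{j+1}$, and the two fibres form a cycle of length $12$.

(iii) Let $\nu$ be the unit vector through the centre of the top face, and put $p=\cos(\pi/5)+\nu\sin(\pi/5)$. The group $\Z^2$ acts transitively on $J$ by the graph automorphisms $g\mapsto p^igz^j$. Since $\langle p\rangle\cap\langle z\rangle=\{\pm1\}$, we have $p^iz^j=1$ exactly when $5\mid i$, $3\mid j$ and $i\equiv j\pmod 2$. Therefore
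\[
p^iz^j\longmapsto 3i+5j \pmod{30}
\]
identifies $J$ with a Cayley graph of $\Z/30$. By (i), its valence is $6$.

The angle $\theta$ between $\nu$ and $t_0$ is the hypotenuse of a spherical triangle with angles $\pi/2$, $\pi/3$, $\pi/5$. Hence $\cos\theta=\cot(\pi/5)\cot(\pi/3)$, and
\[
\mathrm{Re}(p^iz^{-1})=\cos\frac{i\pi}{5}\cos\frac{\pi}{3}+\sin\frac{i\pi}{5}\sin\frac{\pi}{3}\cos\theta=\frac{\sin\bigl((i+1)\pi/5\bigr)}{2\sin(\pi/5)}.
\]
This equals $\cos(\pi/5)$ for $i=1,2$. So $p$, $pz^{-1}$ and $p^2z^{-1}$ are adjacent to the identity. They correspond to the residues $3$, $-2$ and $1$, which together with their negatives account for all six neighbours.
\end{proof}

We can now prove Theorem \ref{thm:main} in the following explicit form.

\begin{thm}\label{thm:explicit}
With $\mu$ as in \eqref{eq:mu}, the map $\lambda=\mu\circ h$ is a proper colouring of $\mathcal{P}$. The manifold $\M_0=\mathbb{H}^4/\ker\lambda$ is orientable and has Euler characteristic $272$, and its fundamental group is universal.
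\end{thm}

\begin{proof}
By Lemma \ref{lem:hopf}(i), the map $h$ sends pairwise adjacent vertices of $K$ to distinct, pairwise cofacial vertices of $\Delta$. So $\lambda$ is proper by Lemma \ref{lem:proper}. Every colour has one or three non-zero entries, so $\M_0$ is orientable. It consists of $2^5$ copies of $\mathcal{P}$, and its Euler characteristic is $32\cdot 17/2=272$.

We check the hypothesis of Proposition \ref{prop:kernel} for the set $J$ of Lemma \ref{lem:hopf}(iii). For a non-trivial character $\chi$ we have $X_\chi=h^{-1}(Y_\chi)$. List $Y_\chi$ as in Lemma \ref{lem:chains}(i). The fibres over its first two members form a connected subgraph, by Lemma \ref{lem:hopf}(ii). By Lemma \ref{lem:hopf}(i), every vertex in a later fibre has a neighbour in the preceding fibre. Hence $X_\chi$ is non-empty and connected. By Lemmas \ref{lem:chains}(ii) and \ref{lem:hopf}(i), it contains a neighbour of every vertex of $J$.

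It follows that $\pi_1(\M_0)=\ker\lambda$ maps onto $W(J)\cong W(H)$ with almost perfect kernel. Proposition \ref{prop:helix} and Lemma \ref{lem:transfer} show that $\pi_1(\M_0)$ is universal.
\end{proof}

\subsection{The topology of the covers of $\M_0$}\label{sec:covers}
Let $G$, $\M$ and $N$ be as in Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:finite}]
If $G$ is finite, then $\mathbb{H}^4/N$ is a closed regular cover of the orientable manifold $\M$, with deck group $G$. Its first homology is finitely generated and vanishes after inverting $2$, so it is a finite $2$-group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:completions}]
Right exactness gives $H_1(\M;\Zh)\cong H_1(G;\Zh)$. Let $Q$ be a finite $p$-group with $p$ odd, or a finitely generated torsion-free nilpotent group. Every non-trivial subgroup of $Q$ maps onto $\Z/p$ or $\Z$, respectively. So every homomorphism $\pi_1(\M)\to Q$ kills $N$ and factors through $G$. Thus $\pi_1(\M)\to G$ induces isomorphisms of the pro-$p$ and Malcev completions.

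To obtain infinitely many manifolds, apply Theorem \ref{thm:main} to $G\times(\Z/2)^j$ and compose with the projection to $G$. The kernel is still almost perfect, while $H_1(\M;\F)$ has dimension at least $j$.
\end{proof}

We close with the role of the prime $2$. The Tits representation of a right-angled Coxeter group is faithful, integral, and trivial modulo $2$. Its reductions modulo powers of $2$ show that the group is residually a finite $2$-group, so it has no non-trivial perfect subgroup. Therefore $\Zh$ cannot be replaced by $\Z$ in Theorem \ref{thm:main}, either for $\M_0$ or for any other manifold covering a compact right-angled polytope.

\end{document}
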